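\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newenvironment{qth}{\par\medskip\noindent{\bf Theorem:}\itshape}{\par\medskip}
\def\Cox{\hfill$\Box$}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\Z{{\bf Z}}
\def\cR{{\cal R}}
\def\cC{{\cal C}}
\def\cT{{\cal T}}

\begin{document}

\begin{center}
{\large\bf DOES UNIFORM TRANSIENCE SURVIVE\\ EVERY I.I.D.\ RANDOM ENVIRONMENT?}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf SUMMARY:}
If the effective resistance from a vertex to infinity is bounded over the
vertices of a graph, then random walk with i.i.d.\ resistances is almost surely
transient, whatever their distribution. The random effective resistances are
tight, and they inherit every concave moment of a single resistor. Every
infinite percolation cluster is transient once $p/(1-p)$ exceeds an absolute
constant times the resistance bound, and this is optimal up to the constant.
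A weighted form of the hypothesis covers all graphs with exponential
intersection tails. It is necessary on trees, but not in general.

\bigskip

Let $G=(V,E)$ be an infinite, connected, locally finite graph. Give its edges
i.i.d.\ resistances $R(e)$ with law $\mu$ on $(0,\infty)$. The associated
random walk in random environment (RWRE) leaves a vertex along $e$ with
probability proportional to $R(e)^{-1}$. Pemantle and Peres (1996) observed
that transience of $G$ passes to the RWRE when $\mu$ has finite mean. They also
proved that two properties of $G$ are equivalent: $(a)$ the RWRE is almost
surely transient for every $\mu$; $(b)$ bond percolation with some parameter
$p<1$ has a transient cluster with positive probability.

This leaves the problem of recognizing these properties from the graph. They
hold for trees with $p_c<1$ (Lyons 1990), for $\Z^d$ with $d\ge3$ (Grimmett,
Kesten and Zhang 1993), for graphs carrying random paths with exponential
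intersection tails (Benjamini, Pemantle and Peres 1998), and for transient
wedges of $\Z^3$ (Angel, Benjamini, Berger and Peres 2006). Hutchcroft (2023),
building on Duminil-Copin et al.\ (2020), proved them for transient transitive
graphs and for bounded degree graphs of isoperimetric dimension greater
than~$4$. On transitive graphs, Diskin et al.\ (2026) extended this to all
$p>p_c$.

The closest earlier work is that of Easo, Severo and Tassion (2024). Write
$\cR(A)$ for the effective resistance from a vertex or finite set $A$ to
infinity when all edges are unit resistors. Call $G$ {\em uniformly transient}
if
$$\cR^*:=\sup_{v\in V}\cR(v)<\infty .$$
They showed that uniform transience implies $p_c<1$, and obtained $(a)$ under
the stronger assumption that the isoperimetric dimension exceeds~$2$.
Hartarsky, Severo and Teixeira (2026) give quantitative isoperimetric
conditions for the existence of an infinite cluster.

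This note proves that uniform transience alone implies $(a)$, and that it
characterizes the uniform versions of $(a)$ and $(b)$. No symmetry,
isoperimetry or bound on the degrees is assumed. Part~$(i)$ below needs only a
weighted form of uniform transience. Even that form is not necessary for $(a)$
(Remark~3), so we do not obtain a deterministic characterization of $(a)$
itself.

We write $\cR_\mu$ for effective resistance to infinity in the network
$\{R(e)\}$, and $\cR_p$ for the same quantity when the open edges of
$p$-percolation are unit resistors and the closed edges are deleted. For a
positive function $h$ on $V$, the symbol $\cR^h$ refers to the deterministic
conductances $h(v)h(w)$ on the edges $vw$. Throughout, $0<p<1$ and $q=1-p$.

\begin{qth}
There is an absolute constant $C$ such that the following hold for every
infinite, connected, locally finite graph $G$.
\begin{quote}
$(i)$ Suppose that $h:V\to(0,1]$ and $K<\infty$ satisfy
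\begin{equation}\label{hyp}
h(v)^2\,\cR^h(v)\le K\qquad\mbox{for all }v\in V .
\end{equation}
(If $G$ is uniformly transient, one may take $h\equiv1$ and $K=\cR^*$.)
If $p/q\ge CK$, then for every finite nonempty $A\subset V$,
\begin{equation}\label{main}
\E\,\bigl(1+q\,\cR_p(A)\bigr)^{-1/2}\ \ge\
\Bigl(1+\frac{Cq}{p}\,\cR^h(A)\Bigr)^{-1/2}.
\end{equation}
In particular $G$ has properties $(a)$ and $(b)$.

$(ii)$ If $G$ is uniformly transient, then for every $\mu$ and every
nondecreasing concave $\varphi:[0,\infty)\to[0,\infty)$,
$$\sup_{v}\ \E\,\varphi(\cR_\mu(v))\le C(1+\cR^*)\int\varphi\,d\mu .$$

$(iii)$ These three conditions are equivalent:
$(a^*)$ for every $\mu$, $\sup_v\P(\cR_\mu(v)>L)\to0$ as $L\to\infty$;
$(b^*)$ $\inf_v\P(\cR_p(v)\le L)>0$ for some $p<1$ and $L<\infty$;
$(c^*)$ $G$ is uniformly transient.
When they hold and $p/q>C\cR^*$, almost surely $p$-percolation has an infinite
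cluster and every infinite cluster is transient.
\end{quote}
\end{qth}

\noindent{\sc Proof:}
We use the following facts from Lyons and Peres (2016, Chapter~2). Effective
resistance is the least energy of a unit flow (Thomson's principle). Its
reciprocal is the infimum of the energies of finitely supported functions equal
to $1$ on the source (Dirichlet's principle). It is increasing in each
resistance (Rayleigh's principle). In a finite network grounded at $b$, the
resistance between $z$ and $b$ is the $(z,z)$ entry of the inverse Laplacian.

For $(i)$ we attach a correlation matrix to each finite network. We then show
that the loss of correlation caused by deleting an edge with probability $q$ is
repaid by strengthening the edge when it is kept. The matrix comes from the
spin $O(N)$ model with $N=\infty$ (see Stanley 1968), but we prove all that we
need about it. Trading one parameter against another in this way follows
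Aizenman and Grimmett (1991) and Duminil-Copin et al.\ (2020). Dario and Garban
(2025) make a related comparison for the diluted XY model by other means.

\medskip
Let $U$ be a finite set. A {\em coupling} is a symmetric matrix $J$ on $U$ with
nonnegative entries and zero diagonal. Inequalities between matrices are meant
entrywise. The positive definite matrices $M$ with unit diagonal form a bounded
convex set. On this set $\log\det M+{\rm tr}(JM)$ is strictly concave and tends
to $-\infty$ at the boundary. It therefore has a unique critical point $M(J)$,
which depends continuously on $J$. Thus $M(J)$ is the unique positive definite
matrix with unit diagonal such that
$$M(J)^{-1}=\Lambda-J\qquad\mbox{for some diagonal matrix }\Lambda .$$
By uniqueness, $M(J)$ splits into blocks along the components of the graph
$\{zw:J_{zw}>0\}$.

Suppose this graph is connected, and fix $b\in U$. For $u:U\to(0,\infty)$, give
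each pair $zw$ the resistance $\sqrt{u(z)u(w)}/J_{zw}$, and put
$$\Phi u(z)=1+(\mbox{effective resistance between $z$ and $b$}).$$
Define $\Phi_s$ in the same way, with one extra resistor of fixed resistance
$s$ between two given vertices $x$ and $y$. Both $\Phi$ and $\Phi_s$ obey the
comparison principle
\begin{equation}\label{comp}
u\le\Phi u\ \mbox{ and }\ \Phi u'\le u'\quad\Longrightarrow\quad u\le u' .
\end{equation}
Indeed, if $\lambda=\max u/u'$ exceeded $1$ and were attained at $z$,
Rayleigh's principle would give
$u(z)\le\Phi(\lambda u')(z)\le1+\lambda(\Phi u'(z)-1)<\lambda u'(z)$.

Let $\Lambda$ be any diagonal matrix for which $\Lambda-J$ is positive
definite, and let $N=(\Lambda-J)^{-1}$. The nonnegative matrix
$\Lambda^{-1/2}J\Lambda^{-1/2}$ has spectral radius less than $1$, so the
Neumann series shows that $N$ has positive entries. Put
$\psi(z)=N_{zb}/\sqrt{N_{bb}}$. For $z\ne b$ we have
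$\Lambda_z\psi(z)=\sum_wJ_{zw}\psi(w)$. Hence
$\bigl(\psi(z)(\Lambda-J)_{zw}\psi(w)\bigr)_{z,w\ne b}$ is the Laplacian,
grounded at $b$, of the conductances $J_{zw}\psi(z)\psi(w)$. The restriction of
$\Lambda-J$ to $U\setminus\{b\}$ has inverse $N_{zw}-\psi(z)\psi(w)$. It
follows that $u=\psi^{-2}$ satisfies $\Phi u(z)=N_{zz}u(z)$. In particular,
\begin{equation}\label{fix}
u(z)=M(J)_{zb}^{-2}\quad\mbox{solves}\quad\Phi u=u .
\end{equation}
Together with (\ref{comp}), this shows that $M(J)$ is increasing in $J$, and
that
\begin{equation}\label{dom}
N_{zz}\le1\mbox{ for all }z\quad\Longrightarrow\quad N\le M(J).
\end{equation}

\medskip
Fix $x\ne y$ and $a\ne b$ in $U$. Let $\Delta$ be the matrix with
$\Delta_{xy}=\Delta_{yx}=1$ and all other entries zero. Write
$F(j)=M(J+j\Delta)_{ab}$ for $j\ge0$. We claim that there is an absolute
constant $C_0$ such that, for every coupling $J$,
\begin{equation}\label{key}
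F\Bigl(\frac{p}{C_0q}\Bigr)\ \le\ q\,F(0)+p\,F(1/q).
\end{equation}
By continuity we may assume that all off-diagonal entries of $J$ are positive.
We shall prove that $F$ is smooth, with
\begin{equation}\label{harnack}
F'(j)>0\quad\mbox{and}\quad|F''(j)|\le96\,F'(j)\qquad(j\ge0),
\end{equation}
and that
\begin{equation}\label{large}
F(j)-F(1)\le8j\,\bigl(F(2j)-F(j)\bigr)\qquad(j>1).
\end{equation}
These imply (\ref{key}) as follows. By (\ref{harnack}), the values of $F'$ on
$[0,3]$ differ by a factor of at most $c_0=e^{288}$. For $j\le2$ this gives
$F(j)-F(0)\le c_0j(F(j+1)-F(j))$. For $j\ge2$ it gives
$F(1)-F(0)\le c_0(F(j)-F(1))$, and (\ref{large}) applies. In both cases, with
$C_0=8(1+c_0)$,
$$F(j)-F(0)\le C_0\,j\,\bigl(F(2j+1)-F(j)\bigr).$$
Take $j=p/(C_0q)$. Then $2j+1\le1/q$, and rearranging gives (\ref{key}).

\medskip
To prove (\ref{harnack}) it is enough to treat $j=0$, since $J$ may be replaced
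by $J+j\Delta$. We first continue $M(J+\zeta\Delta)$ to a complex disk whose
radius does not depend on $U$ or $J$. Let $S=M(J)^{1/2}$. Its columns
$\sigma_z$ are unit vectors. Give the complex symmetric matrices the
Hilbert--Schmidt norm, and let $\Pi$ be the orthogonal projection onto the span
of the matrices $\sigma_z\sigma_z^T$. This span consists of the matrices
$S\Lambda'S$ with $\Lambda'$ diagonal. For $|\zeta|<1/12$ consider the equation
$$X=\zeta\,(I-\Pi)(S\Delta S)-\Pi(X^2+X^3+\cdots).$$
We have $\|S\Delta S\|\le2$. On the ball $\|X\|\le1/4$, the right side has norm
at most $1/6+1/12=1/4$ and Lipschitz constant at most
$\sum_{k\ge2}k4^{1-k}=7/9$. Iteration from $0$ therefore converges uniformly to
a solution $X(\zeta)$, which is holomorphic in $\zeta$ and real for real
$\zeta$. Put
$$M(\zeta)=S(I-X(\zeta))^{-1}S .$$
Since $\Pi(X+X^2+\cdots)=0$, this matrix has unit diagonal. Since
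$X-\zeta S\Delta S$ lies in the range of $\Pi$,
\begin{equation}\label{inv}
\bigl(\Lambda(\zeta)-J-\zeta\Delta\bigr)M(\zeta)=I
\end{equation}
for a diagonal $\Lambda(\zeta)$. Hence $M(\zeta)=M(J+\zeta\Delta)$ for small
real $\zeta$.

The function $t(\zeta)=M(\zeta)_{xy}$ satisfies $t(0)\ge0$ and
$|t(\zeta)-t(0)|\le\|X+X^2+\cdots\|\le1/3$. On the disk
$\Omega=\{|\zeta|<1/24\}$, Cauchy's estimate gives $|\zeta t'(\zeta)|\le1/3$.
Therefore
\begin{equation}\label{re}
{\rm Re}\,\bigl(\zeta(1+t(\zeta))\bigr)'\ge1/3\qquad\mbox{on }\Omega .
\end{equation}

For $g$ holomorphic on $\Omega$ and real on the real axis, define the
continuous function
$$[g](\zeta)=\int_0^1{\rm Re}\,g'({\rm Re}\,\zeta+i\theta\,{\rm Im}\,\zeta)\,d\theta .$$
It equals ${\rm Im}\,g/{\rm Im}\,\zeta$ off the real axis and $g'$ on it. It
obeys the rule $[fg]=[f]\,{\rm Re}\,g+[g]\,{\rm Re}\,f$. Let
$$B=[M],\qquad d_z=[\Lambda_z],\qquad D=\Delta-{\rm diag}(d).$$
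Then $B$ is real and symmetric with zero diagonal. The identity
$M-\overline M=M(\overline M^{\,-1}-M^{-1})\overline M$ gives $B=MDM^*$.

Suppose that $B\ge0$ at some point of $\Omega$. We show that all off-diagonal
entries of $B$ are then strictly positive at that point. The diagonal entries
of (\ref{inv}) give
$$d_z=\sum_wJ_{zw}B_{wz}+{\bf 1}_{\{z\in\{x,y\}\}}\,[\zeta t].$$
By (\ref{re}), $2+d_x+d_y\ge2[\zeta(1+t)]>0$. For $z\notin\{x,y\}$ we have
$d_z\ge0$, and equality would force row $z$ of $B$ to vanish. In that case,
applying $[\,\cdot\,]$ to entry $(z,z')$ of (\ref{inv}) would give
$\sum_wJ_{zw}B_{wz'}=0$ for every $z'$, so that $B=0$. This is impossible,
because $M$ is invertible and $D_{xy}=1$. Thus $d_z>0$ for $z\notin\{x,y\}$.
Every nonzero complex vector $\xi$ with $\xi_y=-\xi_x$ now satisfies
$$\xi^*D\xi=-(2+d_x+d_y)|\xi_x|^2-\sum_{z\ne x,y}d_z|\xi_z|^2<0 .$$
So the Hermitian form $D$ is negative definite on a hyperplane, and hence so is
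$B$. If $B_{zw}=0$ for some $z\ne w$, the form $B$ would vanish on the plane
spanned by the coordinate vectors at $z$ and $w$. That plane meets every
hyperplane in a nonzero vector, which is a contradiction.

The set $\{\zeta\in\Omega:B\ge0\}$ is therefore both open and closed. It
contains $0$, because $M(J)$ is increasing in $J$, so it is all of $\Omega$.
Write $M(\zeta)_{ab}=\sum_k\alpha_k\zeta^k$. Then $\alpha_1>0$, and this
function has positive imaginary part on the upper half of $\Omega$. We finish
with the classical coefficient estimate for such functions (Rogosinski 1932).
For $k\ge1$ and $r<1/24$,
$$\alpha_kr^k=\frac2\pi\int_0^\pi{\rm Im}\,M(re^{i\theta})_{ab}\,\sin k\theta\,d\theta .$$
Since $|\sin2\theta|\le2\sin\theta$, we get $|\alpha_2|\le48\alpha_1$. This
proves (\ref{harnack}).

\medskip
For (\ref{large}) we first check that
\begin{equation}\label{two}
M(J+j\Delta)\le2M(J+\Delta)\qquad(j\ge1).
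\end{equation}
Let $H=M(J+j\Delta)^{-1}$, $Y=\{x,y\}$ and $Z=U\setminus Y$. Block inversion
gives
$$H^{-1}=\begin{pmatrix}0&0\\0&H_{ZZ}^{-1}\end{pmatrix}
+P\begin{pmatrix}1&t\\t&1\end{pmatrix}P^T,\qquad
P=\begin{pmatrix}I\\-H_{ZZ}^{-1}H_{ZY}\end{pmatrix},$$
where now $t=M(J+j\Delta)_{xy}$. Both $H_{ZZ}^{-1}$ and $P$ are nonnegative.
The $2\times2$ matrix in this formula is the inverse of the Schur complement
$H_{YY}-H_{YZ}H_{ZZ}^{-1}H_{ZY}$, whose off-diagonal entry is $-(j+\kappa)$ for
some $\kappa\ge0$. Thus $t/(1-t^2)=j+\kappa$. Define $t_1\in(1/2,t]$ by
$t_1/(1-t_1^2)=1+\kappa$. Replace $j$ by $1$ in the entries $H_{xy}$ and
$H_{yx}$, and adjust $H_{xx}$ and $H_{yy}$ so that the formula holds with $t_1$
in place of $t$. The new matrix is positive definite and has the form
$\Lambda-J-\Delta$. Its inverse $N$ satisfies $H^{-1}/2\le N\le H^{-1}$, so
(\ref{dom}) yields (\ref{two}).

Now let $u_j(z)=M(J+j\Delta)_{zb}^{-2}$ and $s(j)=\sqrt{u_j(x)u_j(y)}/j$. By
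(\ref{fix}) and the parallel law, $u_j$ is a fixed point of the operator
$\Phi_{s(j)}$ built from $J$. For $j>1$, monotonicity and (\ref{two}) give
$$2s(2j)\le s(j)<s(1)\le4j\,s(j).$$
Hence $s(j)=\theta s(1)+(1-\theta)s(2j)$ with $1/(8j)\le\theta<1$. By Thomson's
principle and concavity of the geometric mean, $\Phi_su(z)$ is jointly concave
in $(s,u)$. So $\tilde u=\theta u_1+(1-\theta)u_{2j}$ satisfies
$\tilde u\le\Phi_{s(j)}\tilde u$, and (\ref{comp}) gives $\tilde u\le u_j$. By
convexity of $u\mapsto u^{-1/2}$,
$$F(j)\le\tilde u(a)^{-1/2}\le\theta F(1)+(1-\theta)F(2j).$$
This implies (\ref{large}) and completes the proof of (\ref{key}).

\medskip
We can now prove $(i)$ with the constant $C_1=2C_0$. Put $j=p/(C_0q)$, so that
$j\ge2K$. Let $V_n\supset A$ be finite sets increasing to $V$. Form $G_n$ by
identifying $A$ to a vertex $a$ and $V\setminus V_n$ to a vertex $b$, and
deleting loops. Set $h(a)=\max_Ah$ and $h(b)=1$. Let $\rho_n(z)$ be the
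resistance between $z$ and $b$ in $G_n$ for the conductances $h(z)h(w)$. By
Rayleigh's principle, $h^2\rho_n\le K$ on $G_n$ and $\rho_n(a)\le\cR^h(A)$.

Let $J$ give each edge of $G_n$ the coupling $j$, with parallel edges adding.
The function $u'=2h^{-2}$ satisfies $\Phi u'=1+2\rho_n/j\le u'$. By
(\ref{comp}), the solution $u$ in (\ref{fix}) is at most $u'$. Hence
$$M(J)_{ab}^{-2}=\Phi u(a)\le\Phi u'(a)\le1+\frac{C_1q}{p}\,\cR^h(A).$$
Go through the edges of $G_n$ one at a time, changing the coupling of an edge to
$1/q$ if it is open and to $0$ if it is closed. Call the result $J'$. By
(\ref{key}), no step decreases the expectation of $M_{ab}$, so
$\E M(J')_{ab}\ge M(J)_{ab}$.

If no open path joins $a$ to $b$, then $M(J')_{ab}=0$. Otherwise apply
(\ref{fix}) on the cluster of $b$. There $u\ge1$, so every open edge has
resistance at least $q$. In both cases $M(J')_{ab}\le(1+q\rho_n')^{-1/2}$,
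where $\rho_n'$ is the resistance between $a$ and $b$ through open unit
resistors. As $n\to\infty$, $\rho_n'$ increases to $\cR_p(A)$, and (\ref{main})
follows. The right side of (\ref{main}) is positive, so $(b)$ holds, and hence
so does $(a)$.

\medskip
$(ii)$ For $x\in[0,\infty]$ we have
$\frac14\min(x,1)\le1-(1+x)^{-1/2}\le x/2$. Part~$(i)$ with $h\equiv1$
therefore gives
\begin{equation}\label{trunc}
\E\min\bigl(q\cR_p(A),1\bigr)\le2C_1\,\frac qp\,\cR(A)
\qquad\mbox{if }p/q\ge C_1\cR^* .
\end{equation}
Consequently $\E\min(q\cR_p(v),1)\le2C_1q\cR^*/p$ for every $p$, since this
bound exceeds $1$ in the remaining range.

Fix $L>0$ and let $m=\int\min(x,L)\,d\mu$. We claim that
\begin{equation}\label{minL}
\E\min(\cR_\mu(v),L)\le(2+8C_1\cR^*)\,m .
\end{equation}
This is clear if $m\ge L/2$. Otherwise put $q=m/L$, and call $e$ open when
$R(e)\le L$. This has probability $p_0\ge p>1/2$. Given the set of open edges,
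each open resistance has mean at most $2m$. As in Pemantle and Peres (1996), we
average the energy of a fixed flow, here the unit current flow of the open
subgraph. This shows that the conditional mean of $\cR_\mu(v)$ is at most
$2m\cR_{p_0}(v)$. By Jensen's inequality and Rayleigh's principle,
$$\E\min(\cR_\mu(v),L)\le\E\min(2m\cR_p(v),L)
\le2L\,\E\min(q\cR_p(v),1)\le8C_1\cR^*m .$$
This proves (\ref{minL}), and monotone convergence extends it to $L=\infty$. On
$(0,\infty)$, every $\varphi$ as in $(ii)$ has the form
$\alpha+\beta x+\int\min(x,L)\,d\nu(L)$, with $\alpha,\beta\ge0$ and $\nu$ a
positive measure. Integrating (\ref{minL}) proves $(ii)$.

\medskip
$(iii)$ Condition $(a^*)$ with $\mu=\delta_1$ gives $(c^*)$, and so does
$(b^*)$, because $\cR_p\ge\cR$. Conversely, assume $(c^*)$. Dividing
(\ref{minL}) by $L$ gives $(a^*)$, since $m/L\to0$ by dominated convergence.
Taking $q$ small in (\ref{trunc}) gives $(b^*)$ with $L=1/q$.

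Now let $p/q>C_1\cR^*$. An infinite cluster exists almost surely, by $(i)$ and
the zero-one law. To show that all infinite clusters are transient, we first
note that
\begin{equation}\label{cap}
\cR(A_n)\to0\quad\mbox{whenever finite sets $A_n$ increase to an infinite set.}
\end{equation}
Indeed, for finitely supported $f$, Dirichlet's principle bounds $\sup f^2$ by
$\cR^*$ times the energy of $f$. So every element of the completion of these
functions in the energy norm vanishes at infinity. If (\ref{cap}) failed, there
would be finitely supported $f_n$ of bounded energy with $f_n=1$ on $A_n$. A
weak limit point would equal $1$ on an infinite set, which is impossible.

The rest adapts the sprinkling argument of Hutchcroft (2023, Section~2). Choose
$p'<p$ with $p'/(1-p')\ge C_1\cR^*$. Realize both percolations by independent
uniform labels on the edges. Let $\cT$ be the union of the vertex sets of the
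transient $p'$-clusters, and let $W=V\setminus\cT$. Changing finitely many
labels inside $W$ does not change $\cT$. Hence, given $\cT$, the labels on
edges touching $W$ are independent. They are uniform on $[0,1]$ inside $W$, and
uniform on $(p',1]$ between $W$ and $\cT$. In particular, almost surely $W$ is
such that $p'$-percolation on it has no transient cluster with probability one.

Let $\cC$ be the $p$-cluster of a vertex $v$, and let ${\cal E}$ be the event
that $\cC$ is infinite and recurrent. On ${\cal E}$, the cluster $\cC$ avoids
$\cT$, so it coincides with the $p$-cluster $\cC'$ of $v$ in the subgraph
induced by $W$. Given $\cT$ and $\cC'$, the edges joining them are $p$-closed
independently, each with probability $q/(1-p')<1$. So their number $\ell$ is
almost surely finite on ${\cal E}$.

Obtain $\omega$ from the $p'$-percolation by resampling all edges that touch
$\cC$. Then $\omega$ is a $p'$-percolation independent of $\cC$. By
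(\ref{trunc}) and (\ref{cap}), the resistance in $\omega$ from $\cC\cap V_n$ to
infinity decreases to $0$ almost surely when $\cC$ is infinite.

On the other hand, given $\cT$, resampling the edges inside $W$ that touch
$\cC'$ produces a $p'$-percolation on $W$, which has no transient cluster. If
the same fresh variables are used, this configuration agrees on ${\cal E}$ with
$\omega$ inside $W$. Moreover $\omega$ has at most $\ell$ open edges from $W$
to $\cT$. Apply Dirichlet's principle to functions with values in $[0,1]$ that
vanish on $\cT$ and have arbitrarily small energy inside $W$. It shows that, on
${\cal E}$, the resistance in $\omega$ from $\cC\cap V_n$ to infinity is at
least $1/\ell$ for every $n$. Therefore $\P({\cal E})=0$. All parts of the
theorem hold with $C=8C_1$. \Cox

\bigskip
\noindent{\bf Remarks:}

\medskip
\noindent 1. {\em The thresholds are optimal up to the value of $C$.}
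The $(d+1)$-regular tree has $\cR^*=d/(d^2-1)$ and $p_c=1/d$. The $3$-regular
tree with each edge divided into $\ell$ edges has
$2\ell/3\le\cR^*\le7\ell/6$ and $p_c=2^{-1/\ell}$. In both families
$p_c/(1-p_c)\ge\frac67\cR^*$, so $(iii)$ has the right order for small and for
large $\cR^*$. Unlike the transitive case, the range in $(iii)$ cannot be
extended to all $p>p_c$. To see this, attach a once subdivided binary tree to
each vertex of $\Z^2$ and take $1/2<p<1/\sqrt2$.

Part~$(i)$ is sharp on {\em every} tree. If $K_0$ is the infimum of the
constants possible in (\ref{hyp}), then
$$K_0\le\frac{p_c}{1-p_c}\le CK_0 .$$
The second inequality follows from $(i)$. For the first, let $p_c<\tau<1$ and
$j=\tau/(1-\tau^2)$. By Lyons (1990) there is a probability measure $\nu$ on
rays from the root which gives the rays through $z$ mass at most
$c\tau^{|z|}$. Let $z\wedge\xi$ be the last ancestor of $z$ on the ray $\xi$,
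and put $h(z)=\int\tau^{|z|-2|z\wedge\xi|}\,d\nu(\xi)$. Then
$h\le c/(1-\tau)$, and we rescale so that $h\le1$. The operator
$$Hf(z)=(j^{-1}+\tau\deg z)f(z)-\sum_{w\sim z}f(w)$$
satisfies $Hh=0$, and $Hg=\delta_v$ for $g=j\tau^{{\rm dist}(\cdot,v)}$. So the
positive function $g/(h(v)h)$ has Laplacian $\delta_v$ for the conductances
$h(z)h(w)$. It dominates the Green function by the maximum principle, which
gives $h(v)^2\cR^h(v)\le j$. Let $\tau\downarrow p_c$. In particular, on trees
(\ref{hyp}) is equivalent to $(a)$.

\medskip
\noindent 2. {\em Exponential intersection tails imply (\ref{hyp}).}
Let $\gamma,\gamma'$ be i.i.d.\ infinite self-avoiding paths from $o$, and let
$|\gamma\cap\gamma'|$ count their common edges. Suppose that
$L=\E(1+\delta)^{|\gamma\cap\gamma'|}<\infty$ for some $\delta>0$. Put
$\tau=(1+\delta)^{-1/2}$ and $j=\tau/(1-\tau^2)$. Let $u$ be the solution
(\ref{fix}) on $G_n$, with $A=\{o\}$ and coupling $j$ on every edge.

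For adjacent $z$ and $w$, the triangle inequality for resistance gives
$u(z)\le u(w)+\sqrt{u(z)u(w)}/j$. Hence $u(z)\le(1+\delta)u(w)$, and the edge
$zw$ has resistance at most $\delta u(w)$. By Thomson's principle, any random
self-avoiding path $\eta$ from $z$ to $b$ satisfies
$$u(z)\le1+\delta\sum_e\P(e\in\eta)^2\,u(e^+),$$
where the sum is over directed edges and $e^+$ is the head of $e$. Stop
$\gamma$ at $b$, and let $\pi(e_1,\dots,e_k)$ be the probability that it
crosses $e_1,\dots,e_k$ in this order. Apply the inequality repeatedly, taking
for $\eta$ the part of $\gamma$ after $e_k$, conditioned on this event. Since
$G_n$ is finite the iteration ends, and
$$u(o)\le\sum_{k\ge0}\delta^k\sum_{e_1,\dots,e_k}\pi(e_1,\dots,e_k)^2\le L .$$
Thus $1\le u(z)\le L(1+\delta)^{{\rm dist}(o,z)}$ uniformly in $n$. Let $h$ be
a pointwise subsequential limit of $u^{-1/2}$. By (\ref{fix}), for each fixed
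$m$ the resistance from $z$ to $V\setminus V_m$ for the conductances $h(z)h(w)$
is at most $jh(z)^{-2}$. So (\ref{hyp}) holds with $K=j$.

\medskip
\noindent 3. {\em Property $(a)$ does not imply (\ref{hyp}), even for planar
graphs of bounded degree.}
Replace each edge in generation $k$ of the binary tree by the grid
$\{0,\dots,2n\}\times\{1,\dots,k\}$ with $n=k^3$, attached at its two bottom
corners. If percolation separates these corners, a closed dual path runs from
the bottom side to another side. When it starts at the $i$th bottom edge, its
length is at least $\min(i,2n+1-i,k)$. So for small $q$ the probability of
separation is at most
$$\frac1{1-3q}\Bigl(2\sum_{i\ge1}(3q)^i+2k^3(3q)^k\Bigr)\le\frac14
\qquad\mbox{for all }k .$$
The crossed grids therefore dominate a Galton--Watson tree of mean $3/2$. On
survival, this tree carries a unit flow of size $O((3/4)^k)$ on each edge of
generation $k$ (Lyons 1990). A crossed grid has resistance at most $3k^4$, so
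the flow has finite energy. Hence $(b)$ and $(a)$ hold.

Suppose that $h$ satisfies (\ref{hyp}). In a grid of generation $k$, let $h_i$
be the maximum of $h$ on column $i$. After shorting each column, the resistance
between columns $i-1$ and $i$ is at least $r_i=1/(kh_{i-1}h_i)\ge1/k$. Put
$L_i=r_1+\dots+r_i$. Reflecting the grid if necessary, assume that
$L_n\le L_{2n}/2$. For $1\le i\le n$, grounding the two end columns shows that
$\cR^h\ge L_i/2$ on column $i$, so $h_i^2\le2K/L_i$. It follows that
$r_{i+1}\ge L_i/(2Kk)$ for $1\le i<n$. Therefore
$$L_n\ge k^{-1}\Bigl(1+\frac1{2Kk}\Bigr)^{k^3-1},$$
which exceeds $2^k$ for large $k$. Generation $k$ has only $2^k$ grids, so
shorting the tree vertices of each generation shows that $\cR^h=\infty$. This
contradicts (\ref{hyp}).

\end{document}
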